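# Exact Cut Sparsifiers in Minor-Free Graphs: Vortices Cost a Second Exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** An *exact cut sparsifier*, or *mimicking network*, of a capacitated graph with $k$ terminals is a graph that has the same minimum cut value for every bipartition of the terminals. Size $2^{2^k}$ is always enough. Single-exponential size is enough for planar graphs [Krauthgamer and Rika, SODA 2013] and for quasi-bipartite graphs [Das, Kumar and Vaz, MFCS 2024]. It has remained open whether the planar bound extends to all graphs that exclude a fixed minor.

We show that it does not. For an absolute constant $h$, there are $K_h$-minor-free networks all of whose exact cut sparsifiers, contraction-based or not, have $2^{2^{\Omega(k)}}$ vertices. We also locate the cause. Of the four ingredients of the graph minor structure theorem, surfaces, apices and clique-sums together still allow sparsifiers of size $2^{O(k)}$. The lower bound comes from a single vortex of constant width, which we show can simulate arbitrary Boolean circuits.

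## 1 Introduction

Vertex sparsification replaces a large network by a small one that behaves in the same way on a set of $k$ terminals. Its most basic form asks that the minimum cut between every subset of the terminals and the remaining terminals keep its exact value. Hagerup et al. [7] introduced these sparsifiers and showed that $2^{2^k}$ vertices suffice: two vertices that lie on the same side of each minimum cut can be merged. Later improvements [1, 10] are still doubly exponential.

Much smaller sparsifiers are known for several classes of graphs. Graphs of bounded treewidth need only $O(k)$ vertices [2]. Planar graphs need $2^{\Theta(k)}$, by the upper bound of Krauthgamer and Rika [11] and the lower bound of Karpov, Pilipczuk and Zych-Pawlewicz [9]. Das, Kumar and Vaz [5], and independently Chen and Tan [3], gave sparsifiers of size $2^{\operatorname{poly}(k)}$ for quasi-bipartite graphs.

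Bounded-treewidth graphs and planar graphs are the standard examples of minor-closed classes, and results that hold for both often extend to every class excluding a minor. This raises the question whether *minor-free networks have exact cut sparsifiers of single-exponential size*. As far as we know, nothing better than the general upper bound was known even for planar graphs with one apex vertex. In the other direction, the best published lower bound against arbitrary sparsifiers is $2^{\Omega(k)}$ [9, 10, 11]. A doubly exponential example appears in [9], but it applies only to contractions, and its graphs have unbounded clique minors.

**Our Results.** We answer the question in the negative and identify the obstruction:

1. For an absolute constant $h$, there are $K_h$-minor-free networks with $k=4\ell+13$ terminals whose exact cut sparsifiers all have more than $2^{2^\ell}$ vertices (Theorem 3.1). The sparsifier may be any graph.
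2. Networks built by clique-sums from graphs of bounded genus with boundedly many apices have contraction-based exact cut sparsifiers of size $2^{O(k)}$ (Theorem 4.1).

Thus the worst-case size for $K_h$-minor-free networks is $2^{2^{\Theta(k)}}$ for every sufficiently large fixed $h$. The second result covers all the constructions in the structure theorem of Robertson and Seymour [14] except vortices. By Thilikos and Wiederrecht [15], it applies to every class that excludes a shallow-vortex minor. It is tight up to the constant in the exponent for every such class that contains the planar graphs [9]. We do not determine the least $h$ for which the first result holds.

The proofs of statements marked with (\*) are in the appendix.

**Related Work.** Chen, Tan and Yang [4] recently proved lower bounds for approximate flow sparsifiers. Our results concern exact cut values and arbitrary capacities.

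**Techniques.** Our arguments have parallels with the polyhedral view of Das, Kumar and Vaz [5]. There, the hyperplanes $c(S)=c(K\setminus S)$ divide the capacity vectors $c$ of a star into cones. The cone of $c$ determines the side of the center in every minimum cut. Stars in the same cone can therefore be merged, and all stars are generated by those on the walls of the cones.

The upper bound also merges vertices that behave alike. A piece hanging on a small separator has boundedly many possible behaviors, just as a star does. It remains to count the behaviors of vertices on a surface, which we do by extending the component counting of [11] to tolerate apices.

The stars in the lower bound can be described in terms of these cones. A star in the interior of its cone ignores light additional edges, so it acts as a logic gate. Layered stars with rapidly decreasing capacities were already used in [9]. A star on a wall is undecided, so a light edge controls it. We join many such stars in a path and use two circuits to display the coordinates of a Gray code on it. The resulting cut function satisfies linear equalities that force every sparsifier to contain a long path. The use of a Gray code resembles the constructions of solution graphs of exponential diameter in [6].

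The main difficulty is that these circuits are monotone, and monotone circuits cannot cross wires in the plane [12]. A vortex lets only a constant number of wires cross at a time, and only along one face. We show that a memory with about $d/2$ states, together with five planar wires, can simulate a memory with $d$ states. Iterating this simulation turns a constant-width vortex into a memory of any size.

## 2 Preliminaries

A *network* is an undirected graph $G=(V,E)$ with positive capacities $u$ and a set $K\subseteq V$ of $k$ terminals. We write $u(X)$ for the capacity of the edges leaving $X$, and $u(X,Y)$ for the capacity of the edges between disjoint sets $X$ and $Y$. A *cut for* $S\subseteq K$ is a set $X$ with $X\cap K=S$. A *min-cut* for $S$ is such a cut of least capacity, and $\kappa(S)$ is that capacity. For all $X,Y\subseteq V$,

$$u(X)+u(Y)=u(X\cap Y)+u(X\cup Y)+2u(X\setminus Y,\,Y\setminus X). \tag{1}$$

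Hence the min-cuts for $S$ are closed under union and intersection. We denote the smallest by $\operatorname{mc}(S)$ and the largest by $\operatorname{MC}(S)$.

**Cut sparsifiers.** An *exact cut sparsifier* of $G$ is a network with the same terminals and the same function $\kappa$. Its size is its number of vertices. It is *contraction-based* if it is obtained from $G$ by identifying vertices.

The *profile* of a vertex in a family of sets records which members contain it. Identifying all vertices that have the same profile in $(\operatorname{mc}(S))_{S\subseteq K}$ gives an exact cut sparsifier [7].

**Tight pairs.** Sets $S,S'\subseteq K$ form a *tight pair* if
$$\kappa(S)+\kappa(S')=\kappa(S\cap S')+\kappa(S\cup S').$$
A network and its exact sparsifiers have the same tight pairs.

**Vortices.** Joret and Wood [8] bound the clique minors of a graph in terms of its genus, apices and vortices. We need only the following special case, with genus zero and one vortex.

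**Theorem 2.1 ([8]).** *For all $a$ and $c$ there is an $h$ with the following property. Suppose that, after at most $a$ vertices are deleted, $G$ is the union of a graph $G_0$ drawn in a closed disc and pairwise disjoint graphs $W_1,W_2,\dots$ with at most $c$ vertices each. Suppose that each $W_i$ meets $G_0$ only on an arc of the boundary of the disc, and that these arcs are disjoint. Then $G$ has no $K_h$ minor.*

### 2.1 Basic Tools

The first two lemmas are standard consequences of submodularity.

**Lemma 2.2 (\*).** *The following hold in every network.*

- **(a)** *If $S\subseteq S'$, then $\operatorname{mc}(S)\subseteq\operatorname{mc}(S')$ and $\operatorname{MC}(S)\subseteq\operatorname{MC}(S')$. Also, $\operatorname{mc}(K\setminus S)=V\setminus\operatorname{MC}(S)$. In particular, disjoint terminal sets have disjoint smallest min-cuts.*
- **(b)** *If $S,S'$ is tight, then $\operatorname{mc}(S\cup S')=\operatorname{mc}(S)\cup\operatorname{mc}(S')$ and $\operatorname{MC}(S\cap S')=\operatorname{MC}(S)\cap\operatorname{MC}(S')$. Moreover, no edge joins $\operatorname{MC}(S)\setminus\operatorname{MC}(S')$ to $\operatorname{MC}(S')\setminus\operatorname{MC}(S)$.*
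- **(c)** *Let $s,t\in K\setminus S$ be distinct. If $S+s,\,S+t$ is not tight, then $\operatorname{mc}(S+s+t)\setminus\operatorname{MC}(S)$ contains an $s$-$t$-path.*

**Lemma 2.3 (\*).** *For all $S,S'\subseteq K$, every component of $G[\operatorname{mc}(S)\setminus\operatorname{mc}(S')]$ contains a terminal of $S\setminus S'$.*

The next observation says that a star far from a wall of its cone ignores light edges.

**Observation 2.4.** *Let $v$ be a non-terminal. Divide its edges into a star, with leaves $N$ and capacity vector $c$, and other edges of total capacity $\varepsilon$. Let $X$ be a min-cut. If $c(N\cap X)-c(N\setminus X)>\varepsilon$, then $v\in X$. If $c(N\setminus X)-c(N\cap X)>\varepsilon$, then $v\notin X$.*

Otherwise, moving $v$ to the other side would give a cheaper cut.

## 3 A Lower Bound for Minor-Free Graphs

**Theorem 3.1.** *There is a constant $h$ such that, for every $\ell\ge1$, some $K_h$-minor-free network with $4\ell+13$ terminals has no exact cut sparsifier of size at most $2^{2^\ell}$.*

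We first show how to compute with a vortex. We then construct the network, and finally examine its sparsifiers.

### 3.1 Circuits with One Vortex

Fix a finite set $\Omega$ of inputs. A *wire* is a subset of $\Omega$, which we also view as a Boolean function. A *stack* is a sequence of wires, listed from bottom to top. We allow two kinds of moves.

- A *planar move* duplicates a wire, deletes a wire, inserts $\emptyset$ or $\Omega$ anywhere, or replaces two consecutive wires by their union or their intersection.
- A *vortex move* replaces the lowest $j\le214$ wires by at most $214$ wires, each of which is a monotone Boolean function of the old ones.

**Lemma 3.2.** *Let $\Omega=\{0,1\}^\ell$, with coordinate functions $\xi_1,\dots,\xi_\ell$. The stack $\xi_1,\bar\xi_1,\dots,\xi_\ell,\bar\xi_\ell$ can be transformed into any prescribed stack.*

**States.** A *$d$-state* is a pair $\sigma=(\lambda,y)$ consisting of a labeling $\lambda\colon\Omega\to[d]$ and a wire $y$. Write $\omega\preceq_\sigma\omega'$ if $\lambda(\omega)=\lambda(\omega')$ and $y(\omega)\le y(\omega')$.

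- A wire $f$ *follows from* $\sigma$ if $\omega\preceq_\sigma\omega'$ implies $f(\omega)\le f(\omega')$.
- A state $\sigma'$ *follows from* $\sigma$ and a wire $x$ if $\omega\preceq_\sigma\omega'$ and $x(\omega)\le x(\omega')$ together imply $\omega\preceq_{\sigma'}\omega'$.

**Lemma 3.3.** *For each $d$, the $d$-states $\sigma$ can be encoded by stacks $E_d(\sigma)$ so that constant states are encoded by constant wires, and so that the following operations can be carried out at the bottom of a stack, without touching any higher wires.*

- *Write: transform $E_d(\sigma)$ into $E_d(\sigma),f$, whenever $f$ follows from $\sigma$.*
- *Read: transform $E_d(\sigma),x$ into $E_d(\sigma')$, whenever $\sigma'$ follows from $\sigma$ and $x$.*

By reading a constant wire, we can relabel a state or forget part of it.

*Proof.* We use induction on $d$. For $d\le212$, let $E_d(\lambda,y)$ consist of the $d$ wires $\lambda^{-1}(i)$ and the wire $y$. Each operation is then one vortex move.

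For $d>212$, put $d'=\lceil d/4\rceil$ and $d_0=2d'+104<d$. Identify labels with distinct triples in $[d']\times\{0,1\}^2$, so that $\lambda=(\lambda_0,e_1,e_2)$. Define
$$E_d(\lambda,y)=E_{d_0}(\lambda_0,\emptyset),\ w_1,\dots,w_5,\qquad (w_1,\dots,w_5)=(e_1,\bar e_1,e_2,\bar e_2,y).$$
We call the $d_0$-state at the bottom the *inner state*. By induction, it can be read into and written from. *Position $j$* is the place in the stack that normally holds $w_j$, and position $0$ is the inner encoding.

**Blocks and levels.** We maintain a partition of $\Omega$ into *blocks*, initially the classes of $\lambda_0$. Each block has a *level* in $\{0,\dots,5\}$, initially $0$. The inner label identifies the block. On each block, the inner state stores the following additional data.

| Level | 0 | 1 | 2 | 3 | 4 | 5 |
|---|---|---|---|---|---|---|
| Added to the label | – | – | $w_1$ | $w_1$ | $w_1,w_3$ | $w_1,w_3$ |
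| Wire of the state | $0$ | $w_1$ | $0$ | $w_3$ | $0$ | $w_5$ |

Since $w_2=\bar w_1$ and $w_4=\bar w_3$, the inner preorder on a block of level $j$ is exactly the coordinatewise order of $(w_1,\dots,w_j)$. A block is *open* if its level is positive. Each open block uses at most four labels.

**Procedures.** We define four procedures by induction on $j$. The last one is the central one.

$\mathsf{Set}_j(A,f)$ applies when $A$ is a union of blocks, $f\cap A$ follows from the inner state, and the positions below $j$ hold their normal wires. It overwrites the wire in position $j$ with $f$ on $A$. To do so, call $\mathsf{Put}_{j-1}(\Omega\setminus A)$ and intersect the result into position $j$. Then call $\mathsf{Put}_{j-1}(f\cap A)$ and take the union.

$\mathsf{Fetch}_j(A)$, for a block $A$, brings $t=w_j\cap A$ directly above position $0$. It may spoil positions $1,\dots,j-1$, but only on $A$. First call $\mathsf{Put}_{j-1}(A)$ and intersect the result with a copy of $w_j$. This leaves $t$ directly above position $j-1$. Then, for $i=j-1,\dots,1$:

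1. Call $\mathsf{Set}_i(A,\emptyset)$ and merge $t$ into position $i$ by a union. That position now holds $(w_i\setminus A)\cup t$.
2. Call $\mathsf{Put}_{i-1}(A)$ and intersect the result with a copy of position $i$. This leaves $t$ directly above position $i-1$.

Each call involves only lower positions that have not yet been spoiled.

$\mathsf{Open}_j(A)$ raises a block $A$ from level $j-1$ to level $j$. Call $\mathsf{Fetch}_j(A)$ and read $t$ into the inner state. The state with $A$ at level $j$ follows from the old state and $t$. Then repair the stack by calling $\mathsf{Set}_i(A,w_i)$ for $i=1,\dots,j-1$, in this order.

$\mathsf{Put}_j(f)$ applies when $f$ follows from the inner state and positions $1,\dots,j$ hold their normal wires. It inserts $f$ directly above position $j$, has no other net effect, and does not touch higher wires. $\mathsf{Put}_0$ is the inner Write.

For $j\ge1$ and blocks $A,B$, let $f_{A,B}$ equal $f$ on $A\cup B$ and $w_j$ elsewhere. Then
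$$f=\bigcup_A\bigcap_B f_{A,B}. \tag{2}$$
Indeed, $\bigcap_Bf_{A,B}$ agrees with $f$ on $A$. It is also contained in $f$, because every input lies in some $B$.

We evaluate (2) with two accumulator wires above position $j$, the lower one for the intersection and the upper one for the union. For each pair $A,B$:

1. Raise both blocks to level at least $j$.
2. Call $\mathsf{Set}_j(A\cup B,f)$, and intersect a copy of position $j$ into the lower accumulator.
3. Call $\mathsf{Set}_j(A\cup B,w_j)$, and return both blocks to their previous levels.

The call in step 3 is allowed because of step 1.

The procedures $\mathsf{Set}_j$, $\mathsf{Fetch}_j$ and $\mathsf{Open}_j$ call $\mathsf{Put}_i$ only for $i<j$, so the recursion is well founded. By induction, $\mathsf{Put}_j$ has at most $2j$ additional blocks open at any time.

**Writing.** Suppose that $f$ follows from $(\lambda,y)$. For each block $A$ in turn, raise $A$ to level $5$. Now $f\cap A$ follows from the inner state. Call $\mathsf{Put}_5(f\cap A)$, merge the result into an accumulator by a union, and return $A$ to level $0$.

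**Reading.** Suppose that $(\lambda',y')$ follows from $(\lambda,y)$ and $x$, and write $\lambda'=(\lambda_0',e_1',e_2')$. Regard $x$ as $w_6$. We process the original blocks one at a time. On processed inputs, the wires $w_1,\dots,w_5$ have their new values, and the blocks are the classes of $\lambda_0'$. Processed and unprocessed blocks are kept distinct.

To process $A$, raise it to level $5$, call $\mathsf{Fetch}_6(A)$, and read $x\cap A$. In this Read, replace the inner state on $A$ by one whose labels record $\lambda'$ and whose wire is $y'$. This is allowed by the hypothesis on $(\lambda',y')$.

The tuple $(e_1,e_2,y,x)$ takes at most $16$ values on $A$ and determines $\lambda'$ there. So $\lambda_0'$ splits $A$ into at most $16$ pieces. We regard these as blocks of level $5$ for the *new* values of $w_1,\dots,w_5$. Install those values by calling $\mathsf{Set}_i(A,w_i)$ for $i=1,\dots,5$. Then return the pieces to level $0$ and merge them with the corresponding processed blocks. When all blocks have been processed, delete $x$ and relabel the inner state as $(\lambda_0',\emptyset)$.

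At any time there are at most $2d'$ blocks of level $0$ and at most $16+10$ open blocks. Hence $2d'+4\cdot26=d_0$ inner labels suffice. ∎

*Proof of Lemma 3.2.* Take $d=2^\ell$ and insert the encoding of a constant state at the bottom. For each $i$, read $\xi_i$ into the wire of the state. Then read $\bar\xi_i$, which allows us to add $\xi_i$ to the label. In the end the labeling is injective, so every wire follows from the state. Write the prescribed wires from top to bottom, and delete the encoding. ∎

### 3.2 The Network

Put $n=2^\ell$ and identify $\Omega=\{0,1\}^\ell$ with $[n]$.

**The path.** We define sequences $\Gamma_i$ of words in $\{0,*,1\}^i$. The sequence $\Gamma_0$ consists of the empty word. The sequence $\Gamma_i$ consists of three parts: $\Gamma_{i-1}$ with $0$ appended to each word, the last word of $\Gamma_{i-1}$ with $*$ appended, and the reverse of $\Gamma_{i-1}$ with $1$ appended to each word. For $i\ge1$, it starts at $0\cdots0$ and ends at $0\cdots01$.

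Let $P$ be the path whose vertices are the words of $\Gamma_n$ in order, from $s$ to $t$. Let $A_i$ and $B_i$ be the sets of vertices whose $i$-th symbol is $0$ and $1$, respectively. For $j<i$, put $C_{ij}=B_j$ if $j=i-1$, and $C_{ij}=A_j$ otherwise. The construction gives three properties.

- **(P1)** $A_i$ and $B_i$ are disjoint, and no edge joins them.
- **(P2)** Every vertex outside $A_i\cup B_i$ lies in $C_{ij}$, and so do its neighbors, for all $j<i$.
- **(P3)** $s\in A_1\cap\dots\cap A_n$ and $t\in A_1\cap\dots\cap A_{n-1}\cap B_n$.

**The left side.** Its terminal set $L$ consists of $2\ell$ terminals for the literals, two constants $\mathbf 0,\mathbf 1$, and two selectors $p,q$.

A *gate* is a non-terminal with one or three input edges from terminals or earlier gates. Its value is the majority of its inputs, where a terminal has value $1$ when it is on the chosen side of the cut. An intersection or a union is a gate whose third input is $\mathbf0$ or $\mathbf1$, respectively.

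Apply Lemma 3.2 to produce, for each inner vertex $v$ of $P$ in order, the two wires
$$a_v=\{i:v\in A_i\},\qquad b_v=\{i:v\in B_i\}.$$
Implement the moves by gates, using circuits of bounded size for the vortex moves. For each $v$, add three gates, computing $a_v\wedge p$, $b_v\wedge q$, and their disjunction $o_v$. We call $o_v$ the *output* at $v$.

Let $\alpha_i\subseteq L$ consist of $\mathbf1$ and the literals that are true on input $i$. We use the following *settings* $\alpha\subseteq L$, each with a *pattern* $\pi(\alpha)\subseteq V(P)$.

| $\alpha$ | $\emptyset$ | $L$ | $\alpha_i$ | $\alpha_i^A=\alpha_i+p$ | $\alpha_i^B=\alpha_i+q$ | $\alpha_i^{AB}=\alpha_i+p+q$ |
|---|---|---|---|---|---|---|
| $\pi(\alpha)$ | $\emptyset$ | $V(P)$ | $\emptyset$ | $A_i$ | $B_i$ | $A_i\cup B_i$ |

Under setting $\alpha$, the output $o_v$ has value $1$ exactly when $v\in\pi(\alpha)$.

**Assembling the network.** The right side is a disjoint copy of the left side, with terminals $R$, outputs $o'_v$, and settings written with $\beta$ in place of $\alpha$.The network $G$ consists of both sides, the path $P$, and three further terminals $Z=\{z_0,z_1,z_2\}$. Its terminal set is $K=L\cup R\cup Z\cup\{s,t\}$, which has size $4\ell+13$. The edges of $P$ have capacity $1/2$. Each inner vertex $v$ of $P$ is the center of a star with
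$$\text{leaves }(o_v,o'_v,z_0,z_1,z_2)\quad\text{and capacities }(2,2,1,2,1). \tag{3}$$
We assign the remaining capacities in reverse topological order. Each input edge of a gate gets capacity one more than the total capacity of the non-input edges of that gate.

**Lemma 3.4.** *$G$ has no $K_h$ minor, for some $h$ independent of $\ell$.*

*Proof.* Delete the eleven vertices consisting of $Z$ and the constants and selectors of both sides. Draw the left side in a rectangle, with wires running from left to right in the order of the stack. Planar moves create no crossings.

For a vortex move, let the wires involved descend to consecutive points of the lower border, and let the new wires rise from the points that follow. Place one-input gates at all of these points. Together with the circuit of the move, they form a graph $W_i$ of bounded size.

The final stack reaches the right end of the rectangle in the order of $P$, so the three gates for each $v$ can be added without crossings. Draw $P$ vertically after them, followed by the mirror image of the left side. All the graphs $W_i$ attach along disjoint arcs of the lower border, so Theorem 2.1 applies. ∎

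**Min-cuts of $G$.** By Observation 2.4 and induction, in every min-cut each gate lies on the side given by its value. For settings $\alpha\subseteq L$ and $\beta\subseteq R$, define the terminal sets
$$\begin{aligned}
\mathsf{And}(\alpha,\beta)&=\alpha\cup\beta\cup\{z_0\}\cup\big(\pi(\alpha)\cap\pi(\beta)\cap\{s,t\}\big),\\
\mathsf{Or}(\alpha,\beta)&=\alpha\cup\beta\cup\{z_0,z_1\}\cup\big((\pi(\alpha)\cup\pi(\beta))\cap\{s,t\}\big).
\end{aligned}$$
For these sets, the leaves of (3) inside the cut carry an odd amount of the total capacity $8$. The two sides of the star therefore differ by at least $2$, whereas the path edges at $v$ have total capacity $1$. By Observation 2.4, the min-cut is unique. It meets $P$ in $\pi(\alpha)\cap\pi(\beta)$ for $\mathsf{And}$, and in $\pi(\alpha)\cup\pi(\beta)$ for $\mathsf{Or}$.

For the terminal set $Z$, in contrast, every star (3) lies on a wall of its cone, with capacity $4$ on each side. If $P$ has $N$ inner vertices, then
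$$\kappa(Z)=\kappa(Z+s+t)=4N,\qquad \kappa(Z+s)=\kappa(Z+t)=4N+\tfrac12. \tag{4}$$

**Lemma 3.5.** *The following pairs $S,S'$ are tight, as are their mirror images.*

| | $S$ | $S'$ | $S\cap S'$ | $S\cup S'$ | Condition |
|---|---|---|---|---|---|
| T1 | $\mathsf{And}(\alpha_i^A,R)$ | $\mathsf{And}(\alpha_i^B,R)$ | $\mathsf{And}(\alpha_i,R)$ | $\mathsf{And}(\alpha_i^{AB},R)$ | |
| T2 | $\mathsf{And}(\alpha_i^{AB},R)$ | $\mathsf{And}(L,\beta)$ | $\mathsf{And}(\alpha_i^{AB},\beta)$ | $\mathsf{And}(L,R)$ | $\pi(\beta)=C_{ij}$ |
| T3 | $\mathsf{And}(\alpha,\beta)$ | $\mathsf{And}(L,\emptyset)$ | $\mathsf{And}(\alpha,\emptyset)$ | $\mathsf{And}(L,\beta)$ | $\pi(\alpha)=\pi(\beta)$ |
| T4 | $\mathsf{Or}(\alpha,\beta)$ | $\mathsf{Or}(L,\emptyset)$ | $\mathsf{Or}(\alpha,\emptyset)$ | $\mathsf{Or}(L,\beta)$ | $\pi(\alpha)=\pi(\beta)$ |
| T5 | $\mathsf{Or}(\alpha_i^A,\emptyset)$ | $\mathsf{Or}(\emptyset,\beta_i^B)$ | $\{z_0,z_1\}$ | $\mathsf{Or}(\alpha_i^A,\beta_i^B)$ | |
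| T6 | $L$ | $\{z\}$ | $\emptyset$ | $L+z$ | $z\in\{z_0,z_2\}$ |

*Proof.* Let $X$ and $X'$ be the min-cuts for $S$ and $S'$. By (1), it suffices to check two things: that $X\cap X'$ and $X\cup X'$ are the min-cuts for $S\cap S'$ and $S\cup S'$, and that no edge joins $X\setminus X'$ to $X'\setminus X$.

For T6, the three nonempty sets put capacity at most $3$ on their side of each star, so their min-cuts avoid $P$. Thus $X$ is the left side, $X'=\{z\}$, and both claims hold.

In T1–T5, the first claim on $P$ follows from the formulas above, (P1) and (P2). Neither difference contains a vertex of $Z$.

In T1, the set $X\setminus X'$ consists of $p$, the vertices of $A_i$, and the gates $a_v\wedge p$ and $o_v$ for inner $v\in A_i$. The set $X'\setminus X$ is described in the same way by $q$ and $B_i$. Both claims follow from (P1).

In T2–T5, the two settings of each side are nested. By monotonicity, so are the two cuts on that side, which gives both claims there. Only the edges of $P$ and the edges from $P$ to the outputs remain.

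- In T2, left vertices can lie only in the difference $X'\setminus X$. A path vertex in $X\setminus X'$ belongs to $\pi(\alpha_i^{AB})$, so its left output, if it has one, lies in both cuts. The right side is symmetric, and (P2) handles the edges of $P$.
- In T3, the set $X'\setminus X$ consists of the left vertices of value $0$ under $\alpha$. None of them is adjacent to $X\cap V(P)=\pi(\alpha)$.
- In T4, the set $X\setminus X'$ consists of the right vertices of value $1$ under $\beta$. None of them is adjacent to $V(P)\setminus\pi(\beta)$.
- In T5, the set $X\setminus X'$ consists of $A_i$ and the left vertices of value $1$. The set $X'\setminus X$ consists of $B_i$ and the right vertices of value $1$. By (P1), no edge joins them. ∎

### 3.3 Every Sparsifier Contains a Long Path

Let $H$ be any exact cut sparsifier of $G$. From now on, $\operatorname{mc}$ and $\operatorname{MC}$ refer to $H$. All we use about $H$ is that it satisfies (4) and Lemma 3.5. Define
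$$D=\operatorname{mc}(Z+s+t)\setminus\operatorname{MC}(Z).$$
By (4) and Lemma 2.2(c), $D$ contains an $s$-$t$-path. We will show that $D$ inherits the structure of $P$.

**Lemma 3.6.** *The set $D$ is*

- **(a)** *disjoint from $\operatorname{MC}(\{z_0,z_1\})$, and contained in $\operatorname{mc}(\mathsf{And}(L,R))$;*
- **(b)** *disjoint from $\operatorname{mc}(\mathsf{And}(L,\emptyset))$, and contained in $\operatorname{MC}(\mathsf{Or}(L,\emptyset))$.*

*The mirror image of (b) also holds.*

*Proof.* Both $\{z_0,z_1\}$ and $K\setminus\mathsf{And}(L,R)=\{z_1,z_2\}$ are subsets of $Z$. So (a) follows from Lemma 2.2(a).

For $z\in\{z_0,z_2\}$, the pair T6 gives $\operatorname{mc}(L+z)=\operatorname{mc}(L)\cup\operatorname{mc}(\{z\})$. The first of these sets is disjoint from $\operatorname{mc}(Z+s+t)$, and the second is contained in $\operatorname{MC}(Z)$. Hence $D$ avoids $\operatorname{mc}(L+z)$, and likewise $\operatorname{mc}(R+z)$. Now (b) follows, since $\mathsf{And}(L,\emptyset)=L+z_0$ and $K\setminus\mathsf{Or}(L,\emptyset)=R+z_2$. ∎

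The next lemma lets us move a pattern from one side to the other.

**Lemma 3.7.** *If $\pi(\alpha)=\pi(\beta)$, then*
$$D\cap\big(\operatorname{mc}(\mathsf{And}(L,\beta))\cup\operatorname{mc}(\mathsf{And}(\alpha,R))\big)\ \subseteq\ \operatorname{MC}(\mathsf{Or}(\alpha,\emptyset))\cap\operatorname{MC}(\mathsf{Or}(\emptyset,\beta)).$$

*Proof.* By T3,
$$\operatorname{mc}(\mathsf{And}(L,\beta))=\operatorname{mc}(\mathsf{And}(\alpha,\beta))\cup\operatorname{mc}(\mathsf{And}(L,\emptyset)),$$
and $D$ avoids the last set. Together with the mirror statement, this shows that a vertex $v$ of the left-hand side lies in $\operatorname{mc}(\mathsf{And}(\alpha,\beta))$. By monotonicity, $v\in\operatorname{MC}(\mathsf{Or}(\alpha,\beta))$.

By Lemma 3.6(b), $v$ also lies in $\operatorname{MC}(\mathsf{Or}(L,\emptyset))$. The pair T4 then gives $v\in\operatorname{MC}(\mathsf{Or}(\alpha,\emptyset))$, and its mirror image gives $v\in\operatorname{MC}(\mathsf{Or}(\emptyset,\beta))$. ∎

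*Proof of Theorem 3.1.* By Lemma 3.4, it remains to bound the size of $H$. Define
$$\hat A_i=D\cap\operatorname{MC}(\mathsf{Or}(\alpha_i^A,\emptyset)),\qquad \hat B_i=D\cap\operatorname{MC}(\mathsf{Or}(\emptyset,\beta_i^B)).$$
For $j<i$, put $\hat C_{ij}=\hat B_j$ if $j=i-1$, and $\hat C_{ij}=\hat A_j$ otherwise. By T5, Lemma 2.2(b) and Lemma 3.6(a), the sets $\hat A_i$ and $\hat B_i$ are disjoint and no edge joins them.

Let $j<i$, and let $\beta$ be a right setting with pattern $C_{ij}$. Lemma 3.6(a), T2 and T1 give
$$D\subseteq\operatorname{mc}(\mathsf{And}(L,R))=\operatorname{mc}(\mathsf{And}(\alpha_i^A,R))\cup\operatorname{mc}(\mathsf{And}(\alpha_i^B,R))\cup\operatorname{mc}(\mathsf{And}(L,\beta)).$$
Applying Lemma 3.7 to each of the three terms, we obtain
$$D\subseteq\hat A_i\cup\hat B_i\cup\hat C_{ij}. \tag{5}$$

Put $U_i=\hat A_1\cap\dots\cap\hat A_i$ and $U_i'=\hat A_1\cap\dots\cap\hat A_{i-1}\cap\hat B_i$. We claim that every path in $H[D]$ between $U_i$ and $U_i'$ has at least $2^i$ edges.

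Such a path has a vertex $v\notin\hat A_i\cup\hat B_i$, which proves the claim for $i=1$. For $i>1$, the inclusions (5) show that $v\in U'_{i-1}$. Both ends of the path lie in $U_{i-1}$. By induction, each of the two subpaths ending at $v$ has at least $2^{i-1}$ edges, which proves the claim.

By (P3), we have $s\in U_n$ and $t\in U'_n$. Hence the $s$-$t$-path in $D$ has more than $2^n=2^{2^\ell}$ vertices. ∎

## 4 Sparsifiers for Graphs without Vortices

In a tree decomposition, an *adhesion set* is the intersection of two adjacent bags. The *torso* of a bag is the graph it induces, with each adhesion set it has with a neighboring bag turned into a clique.

**Theorem 4.1.** *Fix $g$ and $a$. Suppose that $G$ has a tree decomposition with adhesion sets of size at most $a$, in which every torso has Euler genus at most $g$ after at most $a$ vertices are deleted. Then $G$ has a contraction-based exact cut sparsifier of size $2^{O_{g,a}(k)}$.*

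We must bound the number of profiles. The main step is the following lemma.

**Lemma 4.2.** *Let $J$ be a graph of Euler genus at most $g$. Let $\mathcal F$ be a family of $m$ vertex sets that includes $\emptyset$ and $V(J)$. If $J[X\setminus Y]$ has at most $k$ components for all $X,Y\in\mathcal F$, then $J$ has $O((k+g)m^4)$ profiles in $\mathcal F$.*

*Proof.* The graph $J$ has at most $k$ components. With at most $k$ exceptions, every profile therefore occurs at an end of an edge leaving some $X\in\mathcal F$. The complements of the members of $\mathcal F$ satisfy the same hypothesis, so it suffices to count the ends inside $X$. We fix $X$ and show that these ends have $O((k+g)m^3)$ profiles.

**Curves.** Draw $J$ on a surface of Euler genus at most $g$, and take the boundary curves of a thin neighborhood of $J[X]$. Each edge leaving $X$ crosses them once, and no other edge crosses them. Keep the $c$ curves that are crossed, and assume $c\geq1$.

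These curves divide the surface into at least $c+1-g$ regions. Each region contains a component of $J[X]$ or of $J-X$. Hence $c\le2k+g$.

**Runs.** Fix $Y,Y'\in\mathcal F$. Color an edge leaving $X$ *red* if its end in $X$ lies in $Y\setminus Y'$, and *blue* if that end lies in $Y'\setminus Y$. A *run* is a maximal sequence of edges of one color along a curve, ignoring uncolored edges. Let there be $n_r$ red runs and $n_b$ blue runs, and put $n=n_r+n_b$. We will show that $n=O(k+g)$.

Let $U$ be contained in $X$ or in its complement. Link two red runs if they contain red edges with ends in the same component of $J[U]$. Let $\rho_r(U)$ be $n_r$ minus the number of classes generated by these links. Define $\rho_b(U)$ in the same way. If $U$ and $U'$ are disjoint and lie on the same side of $X$, we claim that
$$\rho_r(U)+\rho_b(U')\le n/2+2c+g. \tag{6}$$

Assume $n>0$. Contract each run, along its curve, to a point. The curves that carry runs become loops, or cycles whose vertices alternate in color. Add a monochromatic forest that realizes the links, using $J[U]$, $J[U']$ and halves of colored edges. In the resulting drawn graph, the number of edges exceeds the number of vertices by $\rho_r(U)+\rho_b(U')$. By Euler's formula, it suffices to show that there are at most $n/2+2c$ faces.

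A forest does not separate the surface, so every face borders a curve edge. Nothing is attached to the curves on the side opposite to $U$, so at most $c$ faces border them from that side. At most $c$ further faces border a loop. Every other face has a closed boundary walk that changes color, and so uses at least two of the $n$ curve edges from the side of $U$. This proves (6).

We apply (6) to the three pairs
$$\big((X\cap Y)\setminus Y',\ X\setminus Y\big),\qquad\big(X\setminus Y',\ (X\cap Y')\setminus Y\big),\qquad\big(Y\setminus(X\cup Y'),\ Y'\setminus(X\cup Y)\big).$$
The hypothesis gives $\rho_b(X\setminus Y)\ge n_b-k$ and $\rho_r(X\setminus Y')\ge n_r-k$.

A path in $J[Y\setminus Y']$ crosses the curves only at red edges. Thus the links from its two sides together leave at most $k$ classes of red runs, and
$$\rho_r((X\cap Y)\setminus Y')+\rho_r(Y\setminus(X\cup Y'))\ge n_r-k.$$
The analogous inequality holds for blue. Summing gives $2n-4k\le3n/2+6c+3g$, so $n=O(k+g)$.

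**Counting.** Cut the curves at the start of every run, for every pair $Y,Y'$. This leaves $O((k+g)m^2)$ pieces. On one piece, no pair $Y,Y'$ shows both colors. The profiles of the ends in $X$ along that piece therefore form a chain under inclusion, and so there are at most $m+1$ of them. ∎

*Proof of Theorem 4.1.* As in the treewidth reduction of [5], mark one bag containing each terminal, and close the marked nodes under lowest common ancestors. There are at most $2k$ marked nodes, and every component of the rest of the tree has at most two marked neighbors.

**Marked bags.** Fix a marked bag, and let $A$ be the set of at most $a$ vertices deleted from its torso. Temporarily regard $K'=K\cup A$ as the terminal set, and write $\operatorname{mc}'$ for its smallest min-cuts. Since $\operatorname{mc}(S)=\operatorname{mc}'(\operatorname{mc}(S)\cap K')$, it suffices to count profiles with respect to $K'$.

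For each $A'\subseteq A$, consider the family of the at most $2^k$ cuts $\operatorname{mc}'(S)$ with $S\cap A=A'$. By Lemma 2.2(a), it has a smallest member $X_0$ and a largest member $X_1$. By Lemma 2.3, the difference of any two members has at most $k$ components.

Let $J$ be the subgraph of the torso induced by the vertices of $X_1\setminus X_0$. It avoids $A$, so it has Euler genus at most $g$. A connected subgraph of $G$ meets the bag in a set that is empty or connected in the torso. Hence the traces of the family on $J$ satisfy the hypothesis of Lemma 4.2.

The vertices of the bag outside $J$ add at most two profiles, so the bag has $O((k+g)16^k)$ profiles in this family. Multiplying over the at most $2^a$ choices of $A'$, and summing over the marked bags, we obtain $N=2^{O_{g,a}(k)}$ profiles.

**Other vertices.** A vertex $v$ that lies in no marked bag is separated from the terminals by a set $B$ of at most $2a$ vertices of marked bags. If $\operatorname{mc}(S)$ and $\operatorname{mc}(S')$ agree on $B$, then they agree on $v$ by Lemma 2.3. So the profile of $v$ is a Boolean function of at most $2a$ of the $N$ profiles already counted. This gives at most $2^{2^{2a}}N^{2a}=2^{O_{g,a}(k)}$ further profiles.

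Identifying the vertices that have equal profiles completes the proof. ∎

## A Remaining Proofs

Both proofs are uncrossing arguments of a classical kind; see [13] for the lattice of minimum cuts.

*Proof of Lemma 2.2.* Let $S,S'$ be tight, and let $X,Y$ be any min-cuts for them. The sets $X\cap Y$ and $X\cup Y$ are cuts for $S\cap S'$ and $S\cup S'$. By (1) and tightness, both are min-cuts, and no edge joins $X\setminus Y$ to $Y\setminus X$.

(a) Nested pairs are tight. If $S\subseteq S'$, then $\operatorname{mc}(S)\cap\operatorname{mc}(S')$ is a min-cut for $S$, and $\operatorname{MC}(S)\cup\operatorname{MC}(S')$ is a min-cut for $S'$. This gives both inclusions. Complementation exchanges the min-cuts for $S$ and $K\setminus S$, which gives the identity. If $S$ and $S'$ are disjoint, then
$$\operatorname{mc}(S')\subseteq\operatorname{mc}(K\setminus S)=V\setminus\operatorname{MC}(S).$$

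(b) The set $\operatorname{mc}(S)\cup\operatorname{mc}(S')$ is a min-cut for $S\cup S'$, so it contains $\operatorname{mc}(S\cup S')$. The reverse inclusion follows from (a). The argument for $\operatorname{MC}$ is dual, and the statement about edges was shown above.

(c) Let $X=\operatorname{MC}(S)$ and $Y=X\cup\operatorname{mc}(S+s+t)$. Since nested pairs are tight, $Y$ is a min-cut for $S+s+t$. If $Y\setminus X$ contains no $s$-$t$-path, then it splits into sets $C\ni s$ and $C'\ni t$ with no edge between them. By (1),
$$\kappa(S+s)+\kappa(S+t)\le u(X\cup C)+u(X\cup C')=\kappa(S)+\kappa(S+s+t).$$
The reverse inequality always holds by (1), so the pair is tight. ∎

*Proof of Lemma 2.3.* Put $X=\operatorname{mc}(S)$ and $Y=\operatorname{mc}(S')$. Suppose that a component $C$ of $G[X\setminus Y]$ contains no terminal. No edge joins $C$ to the rest of $X\setminus Y$, so comparing edges gives
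$$u(X\setminus C)+u(Y\cup C)=u(X)+u(Y)-2u(C,Y\setminus X).$$
The two sets on the left are cuts for $S$ and $S'$, so both are min-cuts. This contradicts the minimality of $X$. Hence $C$ contains a terminal, and every terminal in $X\setminus Y$ belongs to $S\setminus S'$. ∎
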